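\documentclass{article}
\usepackage[text={160mm,232mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=true]{hyperref}

\newcommand{\ol}{\overline}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\smt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
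\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{ese}[equation]{Example}

\title{Exceptional automorphisms of modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a modular curve has only modular automorphisms as soon as its level has a prime factor larger than $37$. The bound is optimal, and the rest of the level is arbitrary. In prime level we obtain a complete classification: in genus at least $2$ there are exactly five exceptional cases. This sharpens a theorem of Dose, Lido and Mercuri on prime levels larger than $311$. We also prove their conjecture with an explicit constant: a geometrically connected modular curve of genus at least $313$ has only modular automorphisms. The proofs compare the canonical lifting of Frobenius with its conjugate by an automorphism.
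\end{abstract}

\section{Introduction}

Let $\Gamma<\SL_2(\ZZ)$ be a congruence subgroup and let $X_\Gamma$ be the associated compact modular curve. An element of $\PGL_2^+(\QQ)$ that normalizes $\Gamma$ induces an automorphism of $X_\Gamma$. Such automorphisms are called \emph{modular}, and the others \emph{exceptional}. Exceptional automorphisms always exist in genus $0$ and $1$, so the problem is the following:
\[
\text{which modular curves of genus at least $2$ have an exceptional automorphism?}
\]

For the curves $X_0(n)$ the answer is $n=37,63,108$, by \cite{Ogg77,KM88,Elk90,Har11}. Kamienny \cite{Kam03} showed that the curves between $X_1(p)$ and $X_0(p)$ have none for primes $p>311$, whereas Jeon, Kim and Schweizer \cite{JKS20} found one on the cubic cover $X_{\Delta_3}(37)$ of $X_0(37)$, contradicting an unpublished claim of Momose. The curves attached to Cartan subgroups of prime level $p\ge13$ and to their normalizers have none \cite{Gon16,DLM22}, while $X_{\mathrm{ns}}(11)$ and $X_{\mathrm s}^+(11)$ do \cite{DFGS14,Gon16}.

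The closest work to ours is that of Dose, Lido and Mercuri \cite{DLM26}. They prove that $X_H$ has only modular automorphisms if $p>311$ is prime and $H$ is a proper subgroup of $\GL_2(\FF_p)$ with surjective determinant. Their method requires the gonality to be large and the CM part of the Jacobian to be small. They verify these conditions by computer for the curves of level at most $70$ and genus at least $210$, and they conjecture that there is a $g_0$ such that no geometrically connected $X_H$ of genus at least $g_0$ has an exceptional automorphism.

Our first result replaces $311$ by the optimal constant, and removes the assumptions that the level is prime and the determinant surjective.

\begin{namedtheorem}[Theorem \ref{thm:large prime}]
If the level of $\Gamma$ is divisible by a prime $p>37$, then every automorphism of $X_\Gamma$ is modular.
\end{namedtheorem}

In particular this applies to every $H<\GL_2(\ZZ/m\ZZ)$ with surjective determinant whose reduction modulo some prime $p>37$ dividing $m$ is a proper subgroup of $\GL_2(\FF_p)$. In prime level we settle the small primes as well.

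\begin{namedtheorem}[Theorem \ref{thm:prime level}]
Suppose that $\Gamma$ has prime level $p$ and that $X_\Gamma$ has genus at least $2$. Then $X_\Gamma$ has an exceptional automorphism if and only if the image of $\Gamma$ in $\PSL_2(\FF_p)$ appears in Table \ref{tab:exceptions}.
\end{namedtheorem}

\begin{table}[ht]
\centering
\begin{tabular}{cllc}
\hline
$p$ & Image in $\PSL_2(\FF_p)$ & Curve & Genus\\
\hline
$11$ & cyclic of order $6$ & $X_{\mathrm{ns}}(11)$ & $4$\\
$11$ & dihedral of order $10$ & $X_{\mathrm s}^+(11)$ & $2$\\
$19$ & $A_5$ (either conjugacy class) & $X_{A_5}(19)$ & $2$\\
$37$ & a Borel subgroup & $X_0(37)$ & $2$\\
$37$ & of index $3$ in a Borel subgroup & $X_{\Delta_3}(37)$ & $4$\\
\hline
\end{tabular}
\caption{The exceptional curves of prime level.}
\label{tab:exceptions}
\end{table}

The case of level $19$ does not come from a group with surjective determinant. Thus, in the setting of \cite{DLM26}, the four known examples of prime level are the only ones. For arbitrary level we prove the conjecture above with $g_0=313$.

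\begin{namedtheorem}[Theorem \ref{thm:genus}]
If $X_\Gamma$ has an exceptional automorphism, then its genus is at most $420$, and at most $312$ if $\Gamma=\Gamma_H$ for a group $H$ with surjective determinant. If the level is prime to $2$, $3$, $5$ or $7$, then the genus is at most $25$, $40$, $84$ or $144$, respectively.
\end{namedtheorem}

We do not determine the least possible $g_0$. It is at least $11$, because $X_0(108)$ has genus $10$.

As in \cite{KM88,DLM22,DLM26}, we prove that an automorphism $u$ is modular by showing that it respects a Hecke correspondence $T_\ell$. The difference lies in how we get there. The canonical lifting of Frobenius modulo $\ell^2$ has at most simple poles, located at supersingular points. It differs from its conjugate by $u$ by a rational section of a line bundle of degree $-2\ell(g-1)$. Hence either $u$ preserves the poles, or there are very many of them. This leads to a numerical criterion, Theorem \ref{thm:criterion}, with no hypothesis on the gonality or on complex multiplication.

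Section \ref{sec:frob} studies the reduction of the Hecke correspondence. Section \ref{sec:modularity} contains the criterion and the two theorems on arbitrary level. Section \ref{sec:prime} completes the classification in prime level. All computations in the paper can be done by hand.

\subsection*{Notation and conventions}

We always assume that $-\mathrm I\in\Gamma$. The \emph{level} $n$ of $\Gamma$ is the least positive integer with $\Gamma(n)\subset\Gamma$. We write $X=X_\Gamma$ and $\mu=[\SL_2(\ZZ):\Gamma]$. We denote by $J$ the Jacobian of $X$, by $g$ its genus, by $c$ the number of cusps, and by $e_2,e_3$ the numbers of elliptic points of order $2,3$. The genus formula reads
\begin{equation}\label{eq:delta}
g-1=(1-\delta)\frac{\mu}{12},\qquad\text{where}\quad \delta:=\frac{3e_2+4e_3+6c}{\mu}.
\end{equation}
For $H<\GL_2(\ZZ/m\ZZ)$ containing $-\mathrm I$, we let $\Gamma_H$ be the inverse image of $H$ in $\SL_2(\ZZ)$. If $H$ has surjective determinant, then $X_H(\CC)=X_{\Gamma_H}$.

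The image of $\Gamma$ in $\PSL_2(\FF_p)$ is $\ol\Gamma_p$, and $\Gamma$ is \emph{reducible at $p$} if it fixes a line in $\FF_p^2$. We use Dickson's classification \cite[II.8.27]{Hup67}: for $p\ge5$, a proper subgroup of $\PSL_2(\FF_p)$ lies in a Borel subgroup or in a dihedral group of order $p\pm1$, or is isomorphic to $A_4$, to $S_4$ (only if $p\equiv\pm1\bmod 8$) or to $A_5$ (only if $p\equiv\pm1\bmod5$).

\section{Liftings of Frobenius on modular curves}\label{sec:frob}

In this section $g\ge2$ and $\ell\nmid n$ is a prime. Let $W$ be the ring of Witt vectors of $\ol\FF_\ell$, with Frobenius $\sigma$, and fix an embedding $W\hookrightarrow\CC$. The curve $X$ has a smooth proper model $\cX$ over $W$, which is a component of a coarse moduli scheme. Put $\cX'=\cX^\sigma$, and let $\ol X$, $\ol X'$ be the special fibers. The automorphism scheme of $\cX$ is finite and unramified \cite[Theorem 1.11]{DM69}. Therefore every automorphism of $X$ extends to $\cX$ and is determined by its reduction, which we denote by the same letter.

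Let $\cZ$ be the curve obtained by adding a $\Gamma_0(\ell)$-structure, with its degeneracy maps $\pi_1\colon\cZ\to\cX$ and $\pi_2\colon\cZ\to\cX'$. Let $\cS\subset\ol X$ be the set of supersingular points. For $P=(E,\phi)\in\cS$ put $e(P)=|\Aut(E,\phi)/\{\pm1\}|$, and let
\[
\cS^\circ:=\{P\in\cS: e(P)=1\}.
\]
We need the following results of Deligne and Rapoport \cite[V.1 and VI.6.9]{DR73}.
\begin{itemize}
\item The scheme $\cZ$ is flat over $W$. Its special fiber is the reduced union of two smooth curves, which cross transversally at the supersingular points and nowhere else.
\item The map $(\pi_1,\pi_2)$ sends the first curve isomorphically onto the graph $\Pi$ of the relative Frobenius $F\colon\ol X\to\ol X'$. It sends the second isomorphically onto the transposed graph $\Pi'$ of a purely inseparable map $F'\colon\ol X'\to\ol X$ of degree $\ell$.
\item The completed local ring of $\cZ$ above $P\in\cS$ is $W[[a,b]]/(ab-\ell^{e(P)})$.
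\end{itemize}

The map $\Phi:=F'F$ sends $(E,\phi)$ to $E^{(\ell^2)}$, with the level structure transported by $\ell^{-1}$ times the Frobenius isogeny of degree $\ell^2$. It is the Frobenius endomorphism of a model of $\ol X$ over $\FF_{\ell^2}$. Let $N$ be its number of fixed points. The curves $\Pi$ and $\Pi'$ meet transversally at the $N$ points $(P,F(P))$ with $\Phi(P)=P$, and these include all $P\in\cS$. Moreover
\[
\Pi^2=\Pi'^2=-2\ell(g-1).
\]
Let $\cT\subset\cX\times_W\cX'$ be the image of $\cZ$. It is an integral Cartier divisor with special fiber $\Pi+\Pi'$, and $\cZ\to\cT$ is birational. Over a supersingular point this map is unramified and has a single preimage, so it is an isomorphism there. For $u\in\Aut(X)$ we put $\cT_u:=(u\times u^\sigma)^{-1}(\cT)$.

The first lemma is a version of the modularity criteria of \cite{DLM22} and \cite[Section 3]{DLM26}. The proof given here works for every $\ell$ and every $\Gamma$.

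\begin{lem}\label{lem:hecke}
An automorphism $u$ of $X$ is modular if it preserves the hyperbolic area form $\nu$ of $X$. This is the case if $\cT_u=\cT$.
\end{lem}
\begin{proof}
If $u^*\nu=\nu$, then $u$ preserves the hyperbolic metric, hence the cusps and the elliptic points of each order. So $u$ lifts to an automorphism of the upper half-plane $\HH$ that normalizes the image of $\Gamma$. The lift permutes $\PP^1(\QQ)$, so it lies in $\PGL_2^+(\QQ)$.

Suppose that $\cT_u=\cT$. Over $\CC$, the curve $\cX'$ is $X_{\Gamma'}$ for a group $\Gamma'$ of level $n$, and $\cT$ is the image of $\tau\mapsto(\tau,\alpha\tau)$ for an integral matrix $\alpha$ of determinant $\ell$. In particular $\pi_1^*\nu=\pi_2^*\nu'$, where $\nu'$ is the area form of $X_{\Gamma'}$. Write $u^*\nu=h\nu$ and $(u^\sigma)^*\nu'=h'\nu'$, with $h,h'$ continuous outside finite sets. The automorphism $u\times u^\sigma$ of $\cT$ lifts to its normalization $\cZ_\CC$, and therefore $h\circ\pi_1=h'\circ\pi_2$. As a function on $\HH$, then, $h$ is invariant under the group $\Lambda$ generated by $\Gamma$ and $\alpha^{-1}\Gamma'\alpha$.

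These two groups are dense in different maximal compact subgroups of $\SL_2(\QQ_\ell)$. So the lattice $\Gamma$ has infinite index in $\Lambda$, and $\Lambda$ is not discrete in $\SL_2(\RR)$. The Lie algebra of its closure is non-zero and $\Gamma$-stable, so $\Lambda$ is dense. Hence $h$ is constant, and comparing total areas gives $h=1$.
\end{proof}

Next we count supersingular points, as in \cite{Ogg74}.

\begin{lem}\label{lem:count}
We have
\[
(\ell-1)(g-1)<|\cS^\circ|\le(\ell-1)\frac\mu{12},\qquad
|\cS^\circ|+2|\cS\setminus\cS^\circ|\le(\ell-1+6\delta)\frac\mu{12}.
\]
If $\ell=2$, then $|\cS|=(\mu+3e_2+8e_3)/12$.
\end{lem}
\begin{proof}
For a supersingular elliptic curve $E$, the group $A_E=\Aut(E)/\{\pm1\}$ acts on the $\mu$ level structures on $E$ that define points of $\ol X$. The orbits are the points $P\in\cS$ above $E$, and the stabilizers have order $e(P)$. The mass formula $\sum_E|A_E|^{-1}=(\ell-1)/12$ gives
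\[
\sum_{P\in\cS}\frac1{e(P)}=(\ell-1)\frac{\mu}{12},
\]
which implies the upper bound on $|\cS^\circ|$.

For $\ell=2,3$ there is one curve $E$, with $A_E\cong A_4,S_3$ respectively. For $\ell\ge5$ the groups $A_E$ are trivial, except for at most one of order $2$ and one of order $3$. An element of order $i\in\{2,3\}$ lifts with $E$ to characteristic $0$ by Deuring's theorem, so it fixes $e_i$ level structures. Burnside's lemma now gives
\[
R:=\sum_{P\in\cS}\Big(1-\frac1{e(P)}\Big)\le\frac{e_2}2+\frac{2e_3}3<\frac{\delta\mu}6,
\]
where the first inequality is an equality for $\ell=2$. This proves the formula for $|\cS|$. Since $2-1/e\le3(1-1/e)$ for $e\ge2$, we also get $|\cS^\circ|+2|\cS\setminus\cS^\circ|\le(\ell-1)\mu/12+3R$, as required.

It remains to prove the lower bound. For $\ell\ge3$, the inequality $1/e\le1-1/e$ for $e\ge2$ gives
\[
|\cS^\circ|\ge(\ell-1)\frac\mu{12}-R>(\ell-1-2\delta)\frac\mu{12}\ge(\ell-1)(g-1).
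\]
For $\ell=2$, the group $A_4$ has three subgroups of order $2$ and four of order $3$, so $12|\cS^\circ|\ge\mu-3e_2-4e_3>12(g-1)$.
\end{proof}

Complete $\cZ$ along its first component with the supersingular points removed. The map $\pi_1$ identifies this formal scheme with the completion of $\cX$ along $\ol X\setminus\cS$. Thus $\varphi:=\pi_2\pi_1^{-1}$ is a lifting of $F$ outside $\cS$, whose graph lies in $\cT$. This is the lifting of Deligne and Tate, and its behavior at $\cS$ is classical in level one (see \cite{Dwo69}). For $u\in\Aut(X)$, the map
\[
\varphi_u:=(u^\sigma)^{-1}\varphi\,u
\]
is a lifting of $F$ outside $u^{-1}(\cS)$, whose graph lies in $\cT_u$.

\begin{prop}\label{prop:poles}
If $u\in\Aut(X)$ does not preserve $\cS^\circ$, then $|\cS^\circ|\ge\ell(g-1)$.
\end{prop}
\begin{proof}
Two liftings of $F$ modulo $\ell^2$ on an open subset of $\ol X$ differ by a section of $F^*T_{\ol X'}$. We may therefore define the order of the pole of a lifting at a point $P$, by comparison with any lifting defined near $P$. We claim that $\varphi\bmod\ell^2$ has a simple pole at each point of $\cS^\circ$ and no other pole.

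Let $P\in\cS$. Choose a local coordinate $x$ on $\cX$ vanishing at $P$, put $y=x^\sigma$, and let $f(x,y)$ be a local equation of $\cT$ at $(P,F(P))$. We compare $\varphi$ with the lifting defined by $y\mapsto x^\ell$, writing $\varphi^*y\equiv x^\ell+\ell\lambda\pmod{\ell^2}$ with $\lambda$ a rational function on $\ol X$. Since $\Pi\subset\cT$, we have $f(x,x^\ell)=\ell\, b(x)$ with $b$ regular at $P$. As $f$ vanishes on the graph of $\varphi$, Taylor's formula gives
\[
b(x)+\lambda\cdot\frac{\partial f}{\partial y}(x,x^\ell)\equiv0\pmod\ell .
\]
Modulo $\ell$, the partial derivative has a simple zero at $P$, because $\Pi$ and $\Pi'$ are transversal. So $\lambda$ has at most a simple pole, and it has one if and only if $\ell^2\nmid f(0,0)$. Since $f\bmod\ell$ lies in $(x,y)^2$, this condition says that $f\notin(\ell,x,y)^2$, that is, that $\cT$ is regular at $(P,F(P))$. This is equivalent to $e(P)=1$, and the claim follows.

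By transport of structure, $\varphi_u\bmod\ell^2$ has simple poles exactly at $u^{-1}(\cS^\circ)$. As this set differs from $\cS^\circ$, the difference of the two liftings is a non-zero rational section of $F^*T_{\ol X'}$. Its polar divisor has degree at most $2|\cS^\circ|$, and the line bundle has degree $-2\ell(g-1)$. Hence $2|\cS^\circ|\ge2\ell(g-1)$.
\end{proof}

\begin{lem}\label{lem:commute}
If $g\ge6$ and $u\in\Aut(X)$ preserves $\cS^\circ$, then $u$ commutes with $\Phi$.
\end{lem}
\begin{proof}
The maps $\Phi$ and $u^{-1}\Phi u$ are purely inseparable of the same degree, so $u^{-1}\Phi u=v\Phi$ for some $v\in\Aut(\ol X)$. Both fix $\cS^\circ$ pointwise, hence so does $v$. Suppose that $v\ne1$, and let $w$ be a power of $v$ of prime order $r$.

The different of $\ol X\to\ol X/\langle w\rangle$ has exponent at least $r-1$ at each point of $\cS^\circ$, and at least $2(r-1)$ if $r=\ell$. By Lemma \ref{lem:count}, its degree exceeds $2g-2$ in all cases. So the quotient has genus $0$ by Riemann--Hurwitz, and $1+w+\dots+w^{r-1}$ vanishes on the Jacobian. By the Lefschetz formula, the $r$ maps $w^i\Phi$ have on average $\ell^2+1$ fixed points. Each of them fixes $\cS^\circ$. Also, $w$ has at most $2g+2$ fixed points. Therefore
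\[
(\ell-1)(g-1)<|\cS^\circ|\le\min\{\ell^2+1,\ 2g+2\}.
\]
As $g\ge6$, the first bound is violated for $\ell\le3$ and the second for $\ell\ge5$.
\end{proof}

The last step is a rigidity statement for liftings of $\Pi+\Pi'$, in the spirit of Ihara \cite{Iha82}.

\begin{prop}\label{prop:rigid}
If an exceptional automorphism $u$ commutes with $\Phi$, then
\[
N\ge|\cS\cup u^{-1}(\cS)|\ge2\ell(g-1).
\]
\end{prop}
\begin{proof}
The first inequality is clear. The special fiber of $\cT_u$ consists of $\Pi$ and the transposed graph of $u^{-1}F'u^\sigma$. Since $u^{-1}F'u^\sigma F=u^{-1}\Phi u=F'F$, this special fiber is $\Pi+\Pi'$. By Lemma \ref{lem:hecke} we have $\cT_u\ne\cT$, so there is a largest $m\ge1$ such that $\cT_u$ and $\cT$ agree modulo $\ell^m$. They have local equations $f+\ell^mb$ and $f$, and the functions $b$ define a non-zero section $s$ of the normal bundle $\cO(\Pi+\Pi')|_{\Pi+\Pi'}$.

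If $s$ vanished on $\Pi$, it would be a non-zero section of $\cO(\Pi')|_{\Pi'}$, which has negative degree. So $s|_\Pi$ is a non-zero section of a line bundle of degree $\Pi\cdot(\Pi+\Pi')=N-2\ell(g-1)$. It is now enough to show that $s$ vanishes at $(P,F(P))$ for every fixed point $P$ of $\Phi$ outside $\cS\cup u^{-1}(\cS)$.

Both $\varphi$ and $\varphi_u$ are defined at such a point. In coordinates as above, let $y=\eta(x)$ and $y=\eta_u(x)$ be their graphs, with $\eta,\eta_u\in W[[x]]$. Then $f=(y-\eta)f_2$, where $f_2$ reduces to an equation of $\Pi'$. Substituting $y=\eta_u$ in $f+\ell^mb$ gives
\[
(\eta_u-\eta)\,f_2(x,\eta_u)=-\ell^m\,b(x,\eta_u).
\]
Modulo $\ell$, the series $f_2(x,\eta_u)$ is non-zero and vanishes at $x=0$. Hence $\ell^m$ divides $\eta_u-\eta$, and $b(x,\eta_u)\bmod\ell$ vanishes at $x=0$.
\end{proof}

\section{Modularity in arbitrary level}\label{sec:modularity}

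\subsection{A numerical criterion}

Part (1) of the following theorem amounts to Ihara's bound \cite{Iha81} on $N$. We derive it from the Hodge index theorem, as in \cite{HP14}, and then adapt the computation to two conjugate Frobenius maps.

\begin{thm}\label{thm:criterion}
Suppose that $g\ge2$, let $u$ be an exceptional automorphism of $X$, and let $\ell\nmid n$ be a prime.
\begin{enumerate}
\item[(1)] If $u$ commutes with $\Phi$, then $g\le(\ell+1)^3/(2\ell)$.
\item[(2)] In any case, $g\le2(\ell+1)^3/\ell-2$.
\item[(3)] If $g\ge7$, or if $g=6$ and $\ell\ge3$, then $\delta\ge1/\ell$.
\end{enumerate}
\end{thm}
\begin{proof}
Put $x=g-1$. For a non-constant map $\psi\colon\ol X\to\ol X$, let $[\psi]$ be its graph and $[\psi]^t$ the transposed graph. Both have self-intersection $-2x\deg\psi$. By the Castelnuovo--Severi inequality, a real divisor $D$ on $\ol X\times\ol X$ of degree $d$ over both factors satisfies $D^2\le2d^2$.

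(1) By Proposition \ref{prop:rigid} we have $N\ge2\ell x$. Let $s=2\ell/(\ell+1)$, let $a=2\ell-s$, and take $D=[\Phi]+[\Phi]^t+a[1]$, so that $d=(\ell+1)^2-s$. Since $[\Phi]\cdot[1]=N$ and $[\Phi]\cdot[\Phi]^t\ge N$, we get
\[
D^2\ge-4\ell^2x+2N+4aN-2a^2x\ge2x\big(2\ell(\ell+1)-s^2\big)=2xsd .
\]
Hence $x\le d/s=(\ell+1)^3/(2\ell)-1$.

(2) We may assume that $g\ge6$ and, by (1), that $\Psi:=u^{-1}\Phi u$ equals $v\Phi$ with $v\ne1$. Lemma \ref{lem:commute} and Proposition \ref{prop:poles} give $N\ge|\cS^\circ|\ge\ell x$. Let now $s=\ell/(\ell+1)$, $a=2\ell-s$ and $b=\ell-s$, and take
\[
D=O+a[1]+bV,\qquad O=[\Phi]+[\Phi]^t+[\Psi]+[\Psi]^t,\qquad V=[v]+[v]^t,
\]
so that $d=2(\ell+1)^2-3s$. The map $\Psi$ also has $N$ fixed points, and the four components of $O$ are distinct. Thus $O^2\ge-8\ell^2x+4N$ and $O\cdot[1]=4N$. The numbers $[v]\cdot[\Psi]$ and $[v]\cdot[\Phi]^t$ count the fixed points of $\Phi$ and of $v\Phi$, so both equal $N$.

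If $v^2\ne1$, it follows that $O\cdot V\ge4N$ and $V^2\ge-4x$. If $v^2=1$, then $[v]=[v]^t$, so $O\cdot V=8N$ and $V^2=-8x$. Since $8bN-4b^2x\ge0$, in both cases $2b\,O\cdot V+b^2V^2\ge8bN-4b^2x$. Finally $V\cdot[1]\ge0$. Therefore
\[
D^2\ge-8\ell^2x+4N+8aN-2a^2x+8bN-4b^2x\ge2x\big(2\ell(\ell+1)-3s^2\big)=2xsd,
\]
and $x\le d/s=2(\ell+1)^3/\ell-3$.

(3) If $u$ does not preserve $\cS^\circ$, then Proposition \ref{prop:poles} and Lemma \ref{lem:count} give $\ell x\le(\ell-1)\mu/12$. By \eqref{eq:delta}, this says that $\delta\ge1/\ell$. If $u$ preserves $\cS^\circ$, then it commutes with $\Phi$ by Lemma \ref{lem:commute}. For $\ell=2$, part (1) would give $g\le6$, so $\ell\ge3$. Proposition \ref{prop:rigid} and Lemma \ref{lem:count} give
\[
2\ell(1-\delta)\frac\mu{12}\le|\cS\cup u^{-1}(\cS)|\le|\cS^\circ|+2|\cS\setminus\cS^\circ|\le(\ell-1+6\delta)\frac\mu{12}.
\]
Hence $\delta\ge(\ell+1)/(2\ell+6)\ge1/\ell$.
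\end{proof}

Equality can hold in part (3), and an automorphism need not commute with $\Phi$. Both phenomena occur on a double cover of $X_0(63)$.

\begin{ese}
Define $\rho\colon\Gamma_0(7)\to\SL_2(\FF_3)$ by sending $\gamma=\smt a***$ to $\left(\frac a7\right)\gamma\bmod3$. This map is surjective, and its kernel $\Gamma$ contains $-\mathrm I$ and has level $21$. The cover $X\to X_0(7)\cong\PP^1$ is branched at the two cusps and the two elliptic points. All four local monodromies have order $3$, hence trace $-1$. So $\mu=192$, $g=9$ and $\delta=1/2$.

Let $\iota$ be an involution of $\PP^1$ that exchanges each cusp with an elliptic point. It is a hyperelliptic involution of the four-punctured sphere, so it fixes every non-peripheral simple closed curve up to isotopy and orientation \cite[Section 2.2.5]{FM12}. Thus the representations $\rho$ and $\rho\circ\iota_*$ of the fundamental group have equal traces on all simple closed curves. By the Fricke trace identities they have the same character, and being absolutely irreducible they have the same kernel. So $\iota$ lifts to an automorphism of $X$, which is exceptional because it does not preserve the cusps. For $\ell=2$ we have $\delta=1/\ell$, and by part (1) the lift does not commute with $\Phi$.
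\end{ese}

\subsection{Counting cusps and elliptic points}

To apply the criterion we bound $\delta$ by local factors. Some care is needed, because the closure of $\Gamma$ need not be a product of local groups. For $i\in\{2,3\}$, let $\epsilon_i(p)$ be the proportion of the elements of order $i$ of $\PSL_2(\FF_p)$ that lie in $\ol\Gamma_p$.

\begin{lem}\label{lem:local}
If $p\ge7$ divides $n$, then $\ol\Gamma_p\ne\PSL_2(\FF_p)$. Moreover
\[
\delta\le3\prod_{p\mid n}a_p+4\prod_{p\mid n}b_p+6\prod_{p\mid n}c_p,
\]
where $c_p=2/(p+1)$ if $\Gamma$ is reducible at $p$ and $c_p=1/p$ otherwise, and $a_p,b_p$ are as follows:
\[
\begin{array}{c|cccccc}
p&2,\text{ red.}&2,\text{ irred.}&3,\text{ red.}&3,\text{ irred.}&5&\ge7\\\hline
a_p&1/3&1&0&1&1/3&\epsilon_2(p)\\
b_p&0&1&1/2&1/2&2/5&\epsilon_3(p)
\end{array}
\]
\end{lem}
\begin{proof}
Let $G_p=\SL_2(\ZZ_p)$, let $K$ be the closure of $\Gamma$ in $G=\prod_pG_p$, and let $K_p=K\cap G_p$. Then $p\mid n$ if and only if $K_p\ne G_p$. For $p\ge5$, a closed subgroup of $G_p$ having $\PSL_2(\FF_p)$ as a composition factor is all of $G_p$, by \cite[IV.3.4, Lemmas 2 and 3]{Ser68}. For $p\ge7$, Dickson's classification shows that $\PSL_2(\FF_p)$ is not a composition factor of $K/K_p\subset\prod_{q\ne p}G_q$. So $\ol\Gamma_p=\PSL_2(\FF_p)$ forces $K_p=G_p$, which is the first assertion.

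\emph{Cusps.} Let $U=\smt1101$. For $x\in G$, let $w(x)$ be the index in $\widehat\ZZ$ of $\{t:xU^tx^{-1}\in K\}$. This is the width of the cusp attached to $x$, so $c/\mu$ is the mean of $1/w$ for the Haar measure. The $p$-part $w_p$ of $w$ depends only on $x_p$, and equals $1$ exactly when $x_pUx_p^{-1}\in K_p$. Two conjugates of $U$ fixing different lines modulo $p$ generate $G_p$ topologically. So, for $p\mid n$, all conjugates of $U$ in $K_p$ fix the same line modulo $p$. If there are any, this line is stable under $K$, which normalizes $K_p$. Hence the mean of $1/w_p$ is at most $1/p$ in the irreducible case, and at most $\frac1{p+1}+\frac p{p+1}\cdot\frac1p$ in the reducible case. By independence, $c/\mu\le\prod c_p$.

\emph{Elliptic points.} Choose $\gamma_2,\gamma_3\in\SL_2(\ZZ)$ of orders $4$ and $3$. For an open subgroup $L<G$, let $P_i(L)$ be the probability that a random conjugate of $\gamma_i$ lies in $L$. Then $e_i/\mu=P_i(K)$. We enlarge $K$ in two steps, to $K'=KG_3$ and, if necessary, to $K'G_5$.

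Clearly $P_2(K)\le P_2(K')$, and $P_2(K)=0$ if $\Gamma$ is reducible at $3$. We claim that $P_3(K)\le\frac12P_3(K')$ if $3\mid n$. Let $\mathcal C$ and $\mathcal C'$ be the conjugacy classes of $\gamma_3$ in $G_3$ and in $\prod_{q\ne3}G_q$, with their invariant probability measures. The class $\mathcal C'$ is stable under inversion, because $\gamma_3$ and $\gamma_3^{-1}$ are conjugate in $\GL_2(\ZZ)$ and $\det\colon\ZZ_q[\gamma_3]^\times\to\ZZ_q^\times$ is surjective for $q\ne3$. For $y\in\mathcal C'$ put $M_y=\{x\in\mathcal C:(x,y)\in K\}$. This set is empty unless $y\in K'$, so it suffices to show that the measures of $M_y$ and $M_{y^{-1}}$ add up to at most $1$.

This is clear if the two sets are disjoint. If $x$ lies in both, then $x^2\in K_3$, so $x\in K_3$ and $y\in K$. In that case both sets equal $\mathcal C\cap K_3$, whose measure is the proportion of points of $G_3/K_3$ fixed by $\gamma_3$. The elements $\gamma_3$ and $\gamma_2\gamma_3\gamma_2^{-1}$, for the standard generators $\gamma_2,\gamma_3$, generate a normal subgroup of index $4$ of $\SL_2(\ZZ)$. This subgroup is dense in $G_3$, which has no quotient of order $2$. As $K_3\ne G_3$, the two elements have no common fixed point on $G_3/K_3$, so each fixes at most half of the points. This proves the claim.

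Suppose next that $5\mid n$ and $\ol\Gamma_5=\PSL_2(\FF_5)$. The image of $K'\cap G_5$ in this simple group is normal. If it were the whole group, then $A_5$ would be a composition factor of $K\cap(G_3\times G_5)$, hence of $K_5$ because $G_3$ is prosolvable. This contradicts $K_5\ne G_5$. So the image is trivial, which means that the image in $\PSL_2(\FF_5)$ of an element of $K'$ is determined by its components away from $5$. There are $15$ elements of order $2$ and $20$ of order $3$, so $P_i(K')\le\frac1{15}P_i(K'G_5)$. In this case put $K''=K'G_5$, and in all other cases put $K''=K'$.

For $p\ne3$, the images of a random conjugate of $\gamma_i$ in the groups $\PSL_2(\FF_p)$ are independent and uniformly distributed on the elements of order $i$. Hence $P_i(K'')\le\prod_{p\mid n,\,p\ne3}\epsilon_i(p)$. To conclude, note that $\epsilon_2(2)\le1/3$ and $\epsilon_3(2)=0$ in the reducible case, and that a proper subgroup of $A_5$ has at most $5$ elements of order $2$ and $8$ of order $3$.
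\end{proof}

Let $p\ge7$ divide $n$. In the reducible case, comparison with $\Gamma_0(p)$ gives
\begin{equation}\label{eq:borel}
\epsilon_2(p)\le\frac{1+\left(\frac{-1}p\right)}{p+1},\qquad
\epsilon_3(p)\le\frac{1+\left(\frac{-3}p\right)}{p+1}.
\end{equation}
If $\ol\Gamma_p$ has order prime to $p$, as it does in the irreducible case, then it has $i_2\le\max\{15,(p+3)/2\}$ elements of order $2$ and $i_3\le20$ elements of order $3$, and
\begin{equation}\label{eq:nonborel}
\epsilon_2(p)\le\frac{2i_2}{p(p-1)},\qquad\epsilon_3(p)\le\frac{i_3}{p(p-1)}.
\end{equation}
Going through Dickson's list, we find that $(a_p,b_p,c_p)$ is bounded componentwise by
\begin{equation}\label{eq:small}
\left(\tfrac37,\tfrac14,\tfrac14\right)\text{ for }p=7,\qquad
\left(\tfrac3{11},\tfrac2{11},\tfrac16\right)\text{ for }p=11,\qquad
\left(\tfrac17,\tfrac17,\tfrac17\right)\text{ for }p\ge13.
\end{equation}

\begin{prop}\label{prop:delta}
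Let $\ell$ be the smallest prime not dividing $n$. Then $\delta<1/\ell$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\ell\ge17$;
\item[(b)] $\ell=13$, and $\Gamma=\Gamma_H$ for a group $H$ with surjective determinant;
\item[(c)] $n$ has a prime factor $p\ge41$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Using the primes up to $13$ in Lemma \ref{lem:local}, we get $\delta\le\frac9{539}+\frac2{385}+\frac1{252}<\frac1{17}$. Each further prime divides this bound by at least $7$, while the next prime is less than twice as large.

(b) For $p\in\{7,11\}$, the group $\ol\Gamma_p$ is normalized by $H$, hence by an element of $\PGL_2(\FF_p)$ outside $\PSL_2(\FF_p)$. This excludes $S_4$ for $p=7$ and $A_5$ for $p=11$, which are self-normalizing in $\PGL_2(\FF_p)$. For the remaining subgroups we have $a_7\le5/21$, $a_{11}\le7/55$ and $b_{11}\le4/55$. Therefore $\delta\le\frac1{33}+\frac4{275}+\frac1{36}<\frac1{13}$.

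(c) By (a) we may assume that $\ell\le13$. Put $(\alpha,\beta,\kappa)=(3a_p,4b_p,6c_p)$. By \eqref{eq:borel} and \eqref{eq:nonborel}, this triple is bounded by one of the three triples in the table below. The first applies if $\Gamma$ is reducible at $p\in\{41,47,53,59\}$, the second if it is reducible at $p=43$, and the third in all other cases. We apply Lemma \ref{lem:local}, keeping the factors at $p$ and at the primes smaller than $\ell$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{ll|ccc}
\text{Case}&\text{Bound for }\ell\delta&(\frac17,0,\frac27)&(0,\frac2{11},\frac3{11})&(\frac3{31},\frac4{31},\frac6{31})\\\hline
\ell=2&2(\alpha+\beta+\kappa)&6/7&10/11&26/31\\
\ell=3,\text{ irred.\ at }2&3(\alpha+\beta+\frac\kappa2)&6/7&21/22&30/31\\
\ell=3,\text{ red.\ at }2&3(\frac\alpha3+\frac{2\kappa}3)&5/7&6/11&15/31\\
\ell=5,\text{ irred.\ at }2\text{ and }3&5(\alpha+\frac\beta2+\frac\kappa6)&20/21&15/22&30/31\\
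\ell=5,\text{ otherwise}&5(\frac\alpha3+\frac\beta2+\frac\kappa3)&5/7&10/11&25/31\\
\ell=7&7(\frac\alpha3+\frac\beta5+\frac\kappa9)&5/9&7/15&259/465
\end{array}
\]
Every entry is smaller than $1$. By \eqref{eq:small}, passing to $\ell=11$ and then to $\ell=13$ multiplies the last row by at most $\frac{11}7\cdot\frac37<1$ and $\frac{13}{11}\cdot\frac3{11}<1$.
\end{proof}

\subsection{Large genus and large prime factors}

\begin{thm}\label{thm:genus}
If $X_\Gamma$ has an exceptional automorphism, then its genus is at most $420$, and at most $312$ if $\Gamma=\Gamma_H$ for a group $H$ with surjective determinant. If the level is prime to $2$, $3$, $5$ or $7$, then the genus is at most $25$, $40$, $84$ or $144$, respectively.
\end{thm}
\begin{proof}
For $\ell=2,3,5,7,11,13$, the bound in Theorem \ref{thm:criterion}(2) has integer part $25$, $40$, $84$, $144$, $312$, $420$. If $g\ge7$, then Theorem \ref{thm:criterion}(3) and Proposition \ref{prop:delta} show that some prime $\ell\le13$ does not divide $n$, and that we can take $\ell\le11$ when the determinant is surjective.
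\end{proof}

Some curves between $X_1(p)$ and $X_0(p)$ have genus too small for the criterion. We reduce this family, which is the one studied in \cite{Kam03}, to Ogg's theorem \cite{Ogg77}: for a prime $p\ge23$ different from $37$, the group $\Aut(X_0(p))$ is generated by the Fricke involution.

\begin{prop}\label{prop:borel}
Let $p\ge23$ be a prime different from $37$. If $\Gamma_1(p)\subset\Gamma\subset\Gamma_0(p)$, then every automorphism of $X$ is modular.
\end{prop}
\begin{proof}
Let $\pi\colon X\to X_0(p)$ be the projection. At $p$, the variety $J_0(p)$ has toric reduction, while $J/\pi^*J_0(p)$ has potentially good reduction \cite[V.3 and VI.6.9]{DR73}. So they have no common simple factor over $\ol\QQ$, and every $u\in\Aut(X)$ preserves the space $\pi^*H^0(X_0(p),\Omega^1)$.

Since $X_0(p)$ has genus at least $2$, its function field is generated by the functions $\omega_1/\omega_2$ and $d(\omega_1/\omega_2)/\omega_2$, for non-zero holomorphic differentials $\omega_1,\omega_2$. (The second kind is needed only in the hyperelliptic case.) Hence $u$ descends to $X_0(p)$, where it preserves the hyperbolic area form by Ogg's theorem. So $u$ preserves the area form of $X$, and Lemma \ref{lem:hecke} applies.
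\end{proof}

\begin{thm}\label{thm:large prime}
If the level of $\Gamma$ is divisible by a prime $p>37$, then every automorphism of $X_\Gamma$ is modular.
\end{thm}
\begin{proof}
By Theorem \ref{thm:criterion}(3) and Proposition \ref{prop:delta}(c), the statement holds if $g\ge7$, and also if $g=6$ and $n$ is even.

Suppose that $\Gamma$ is irreducible at $p$. By Lemma \ref{lem:local}, the group $\Gamma\cdot\Gamma(p)$ has level $p$. Its index is at least $574$ by Dickson's classification, and it satisfies $\delta<1/2$ by Proposition \ref{prop:delta}(c). By \eqref{eq:delta} its genus exceeds $7$, and so does $g$.

Otherwise we may assume, after conjugation, that $\Gamma\subset\Gamma_0(p)$, and that $g\le6$. Since $X_0(p)$ has genus at least $3$, the map $X\to X_0(p)$ has degree at most $2$. By \cite{Woh64}, the level of $\Gamma$ is the least common multiple of the widths of its cusps. If the map ramifies at a cusp, then $n$ is even and $g=6$, so we are done. If it does not, then $n=p$ and $\smt1101\in\Gamma$, so $\Gamma\supset\Gamma_1(p)$ and Proposition \ref{prop:borel} applies.
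\end{proof}

\section{Explicit determination in prime level}\label{sec:prime}

In this section $\Gamma$ has prime level $p$, and we write $\ol\Gamma=\ol\Gamma_p$. We prove the following result.

\begin{thm}\label{thm:prime level}
Suppose that $g\ge2$. Then $X_\Gamma$ has an exceptional automorphism if and only if $\ol\Gamma$ appears in Table \ref{tab:exceptions}.
\end{thm}

For $p\le7$, the only curve of genus at least $2$ is the Klein quartic $X(7)$, whose $168$ modular automorphisms attain the Hurwitz bound. From now on $p\ge11$ and $\ell=2$.

\subsection{Reduction to finitely many curves}

On the non-CM part, the next lemma is the commutation relation proved in \cite[Section 2]{DLM26}. We give a short proof using Galois representations.

\begin{lem}\label{lem:galois}
Suppose that $p\not\equiv7\pmod8$. Then every automorphism of $X$ commutes with $\Phi$. Every simple CM abelian subvariety of $J$ is an elliptic curve with CM by $\QQ(\sqrt{-p})$, on whose reduction $\Phi$ acts as $-2$. There are none if $p\equiv1\pmod4$.
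\end{lem}
\begin{proof}
The rule $(E,P)\mapsto(E/\langle pP\rangle,\,E[p]/\langle pP\rangle,\,P)$, together with the choice of a value of the Weil pairing, maps $X_1(p^2)$ onto any component of the curve of full level $p$. This gives a covering $X_1(p^2)\to X$ over $W$ that commutes with $\Phi$. So it suffices to prove that $\Phi$ commutes with $\End(J_1(p^2)_{\ol\QQ})$, and to describe the CM factors of $J_1(p^2)$.

The $3$-adic Tate module of $J_1(p^2)$, tensored with $\ol\QQ_3$, is a sum of two-dimensional representations $\rho_f$ attached to newforms $f$. On each of them $\det\rho_f(\Frob_2)=2\langle2\rangle$, so $\Phi$ acts as
\begin{equation}\label{eq:phi}
2\,\rho_f(\Frob_2)^2/\det\rho_f(\Frob_2).
\end{equation}
By \cite[Section 4]{Rib77}, either $\rho_f$ is irreducible on every open subgroup of $\Gal(\ol\QQ/\QQ)$, or $f$ has CM and $\rho_f$ is induced from a character of an imaginary quadratic field. In the second case the associated abelian variety is isogenous to a power of an elliptic curve with CM by that field \cite{Shi71}. The field is unramified outside $p$, so it is $\QQ(\sqrt{-p})$ with $p\equiv3\pmod4$. By hypothesis $2$ is then inert, so $\rho_f(\Frob_2)$ has trace zero and \eqref{eq:phi} equals $-2$.

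Let $L$ be a finite Galois extension of $\QQ$ over which all endomorphisms are defined. There are no non-zero $\Gal(\ol\QQ/L)$-equivariant maps between a CM and a non-CM representation. Between two non-CM representations, these maps form a space of dimension at most one, on which $\Gal(L/\QQ)$ acts by a character. So a non-zero one intertwines the two representations up to a twist. As \eqref{eq:phi} is invariant under twisting, the lemma follows.
\end{proof}

By Theorem \ref{thm:criterion}(1) and Proposition \ref{prop:rigid}, we conclude:
\begin{equation}\label{eq:test}
\text{if $p\not\equiv7\ (\mathrm{mod}\ 8)$ and $X$ has an exceptional automorphism, then $g\le6$ and $N\ge4(g-1)$.}
\end{equation}

Suppose first that $p$ divides $|\ol\Gamma|$, so that after conjugation $X$ lies between $X_1(p)$ and $X_0(p)$. By Proposition \ref{prop:borel} we may assume that $p\in\{11,13,17,19,37\}$, and then \eqref{eq:test} applies. The curves with $2\le g\le6$ are $X_1(13)$, $X_1(17)$, $X_0(37)$, and the covers of $X_0(37)$ of degree $2$ and $3$.

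Suppose now that $p\nmid|\ol\Gamma|$. Then $c=\mu/p$, and \eqref{eq:nonborel} gives
\[
\delta\le\frac6p+\frac{6i_2+4i_3}{p(p-1)}.
\]
For $p=23$ we have $i_2\le13$ and $i_3\le8$, and for $p\ge29$ we have $i_2\le(p+3)/2$ and $i_3\le20$. In both cases $\delta<1/2$. Moreover $\mu\ge203$, so $g\ge7$, and Theorem \ref{thm:criterion}(3) excludes exceptional automorphisms. For $p=11,13,17,19$ we may again assume that $g\le6$, and the genus formula shows that $|\ol\Gamma|(g-1)$ equals
\[
25-3i_2-2i_3,\qquad49-3i_2-2i_3,\qquad132-4i_2-3i_3,\qquad195-5i_2-3i_3,
\]
respectively. Writing $C_m$ for the cyclic group of order $m$ and $D_m$ for the dihedral group of order $2m$, the groups with $2\le g\le6$ are the following:
\[
\begin{array}{c|ccccc|ccc|cc|c}
p&\multicolumn{5}{c|}{11}&\multicolumn{3}{c|}{13}&\multicolumn{2}{c|}{17}&19\\\hline
\text{group}&C_2^2&C_5&C_6&S_3&D_5&D_6&D_7&A_4&D_9&S_4&A_5\\
g&5&6&4&3&2&3&3&3&6&4&2
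\end{array}
\]

The three dihedral cases with $p\in\{13,17\}$ come from normalizers of Cartan subgroups, and they have only modular automorphisms by \cite[Theorem 5.11]{DLM22}. The four curves of level $11$ and $37$ in Table \ref{tab:exceptions} have exceptional automorphisms by \cite{DFGS14,Gon16,Ogg74,JKS20}. The curve $X_1(13)$ has genus $2$ and $12$ modular automorphisms. The only genus $2$ curves with more automorphisms are $y^2=x^6-1$ and $y^2=x^5-x$, whose Jacobians have CM, so Lemma \ref{lem:galois} shows that $X_1(13)$ has no others. We treat the remaining eight cases by counting points.

\subsection{Counting points in characteristic two}

Let $N_k$ be the number of fixed points of $\Phi^k$, so that $N_1=N$. We need only $k\le3$. The supersingular points are counted by Lemma \ref{lem:count}. On the level structures of the Tate curve, $\Phi$ acts as $d=\smt200{1/2}$. On those of an ordinary elliptic curve over $\FF_{4^k}$ with trace of Frobenius $\pm t$, the map $\Phi^k$ acts as an element $\pm\gamma_t$ of $\SL_2(\FF_p)$, where $\gamma_t$ has trace $t/2^k$. Here $t$ is odd and $0<t<2^{k+1}$, and $\gamma_t$ is not scalar because $p^2\nmid4^{k+1}-t^2$. By Deuring's theorem \cite{Deu41}, the number of $j$-invariants with a given $t$ is the Hurwitz class number $\mathcal H(4^{k+1}-t^2)$. For $t=1,3,5,\dots$ these numbers are
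\[
2,1\quad(k=1),\qquad5,4,4,2\quad(k=2),\qquad12,6,12,9,7,8,6,3\quad(k=3).
\]

In particular $N=|\cS|$, unless $\Gamma$ contains an element whose trace modulo $p$ is $1/2$, $3/2$ or $5/2$. For $X_1(17)$ all traces are $\pm2$, so $N=12<16=4(g-1)$. For the double cover of $X_0(37)$ all eigenvalues are squares, so the trace minus $2$ is a square. But $-3/2$, $-1/2$ and $1/2$ are not squares modulo $37$. As $(\mu,e_2,e_3)=(76,0,4)$, we get $N=9<12=4(g-1)$. By \eqref{eq:test}, neither curve has an exceptional automorphism.

In the six cases that are left, $\ol\Gamma$ has order prime to $p$. Let $\chi$ be the permutation character of $\PSL_2(\FF_p)/\ol\Gamma$. A cusp is a free orbit of the unipotent subgroup on these cosets. Since $d^k\ne\pm\mathrm I$, an orbit stable under $d^k$ contains exactly one fixed point. Hence
\begin{equation}\label{eq:Nk}
N_k=|\cS|+\chi(d^k)+\sum_t\mathcal H(4^{k+1}-t^2)\,\chi(\gamma_t).
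\end{equation}
An element of $\PSL_2(\FF_p)$ with squared trace $s$ has order $2,3,4,5$ exactly when $s=0$, $s=1$, $s=2$, $s^2-3s+1=0$, respectively. The character $\chi$ takes the values $e_2$ and $e_3$ on elements of order $2$ and $3$. It takes the value $2$ on elements of order $4$ when $\ol\Gamma=S_4$, and on elements of order $5$ when $\ol\Gamma=C_5$ or $A_5$. It vanishes on all other non-trivial elements. This gives Table \ref{tab:counts}, which displays the non-zero terms of \eqref{eq:Nk} and includes one auxiliary curve of genus $1$.

\begin{table}[ht]
\centering
\small
\begin{tabular}{ccccllll}
\hline
$p$&Group&$(\mu,e_2,e_3)$&$g$&$N_1$&$N_2$&$N_3$\\
\hline
$11$&$C_5$&$(132,0,0)$&$6$&$11+2+1\cdot2=15$&&\\
$11$&$A_4$&$(55,3,4)$&$1$&$8$&&\\
$11$&$S_3$&$(110,6,2)$&$3$&$12$&$12+2\cdot2=16$&$12+6\cdot2+8\cdot6=72$\\
$11$&$C_2^2$&$(165,9,0)$&$5$&$16$&$16$&$16+8\cdot9=88$\\
$13$&$A_4$&$(91,3,4)$&$3$&$11$&$11+4=15$&$11+3+12\cdot4+6\cdot3=80$\\
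$17$&$S_4$&$(102,6,3)$&$4$&$12+2=14$&$12+6+2\cdot2=22$&$12+2+6\cdot2+7\cdot3=47$\\
$19$&$A_5$&$(57,5,3)$&$2$&$8$&$8+5\cdot2+4\cdot2=26$&\\
\hline
\end{tabular}
\caption{Numbers of fixed points of $\Phi$, $\Phi^2$ and $\Phi^3$.}
\label{tab:counts}
\end{table}

The first row is settled by \eqref{eq:test}, since $15<20$. For the others, write the characteristic polynomial of $\Phi$ as $\prod_{i=1}^g(z^2-t_iz+4)$, with $t_i\in[-4,4]$, and put $Q(T)=\prod(T-t_i)$. The relations
\[
N_1=5-\sum t_i,\qquad N_2=17-\sum(t_i^2-8),\qquad N_3=65-\sum(t_i^3-12t_i)
\]
yield the following polynomials:
\[
\begin{array}{ll@{\qquad}ll}
(11,A_4):&T+3,&(13,A_4):&T^3+6T^2+5T-13,\\
(11,S_3):&T(T+3)(T+4),&(17,S_4):&(T+3)(T^3+6T^2+9T+3),\\
(11,C_2^2):&T^2(T+3)(T+4)^2,&(19,A_5):&T^2+3T+1.
\end{array}
\]
In the two cases with $g>3$, we have used that $-3$ is a root. For $(17,S_4)$, the group $S_4$ is intransitive on $\PP^1(\FF_{17})$, so it has a fixed vector in the Steinberg representation. Hence $X_0(17)$, which has $a_2=-1$, is a factor of $J$ and contributes the root $a_2^2-4=-3$. For $(11,C_2^2)$, the root $-3$ comes from the quotient $(11,A_4)$. The other four roots have power sums $-8,32,-128$, so they satisfy $\sum t_i^2(t_i+4)=0$, and each of them is $0$ or $-4$.

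\subsection{The last five cases}

Let $T_2=\pi_{2*}\pi_1^*$, let $T_2^\dagger$ be its dual, and put $Y=T_2^\dagger T_2-4\in\End(J)$. This endomorphism is symmetric for the Rosati involution. Since $T_2$ reduces to $F_*+F'^*$, the reduction of $Y$ is $\Phi_*+\Phi^*$, which has characteristic polynomial $Q^2$. Reduction is injective on $\End(J)$, so every automorphism of $X$ commutes with $Y$ by Lemma \ref{lem:galois}. The second part of the next lemma is a variant of Serre's resultant argument \cite{Ser20}.

\begin{lem}\label{lem:signs}
Let $u$ be an automorphism of one of the five remaining curves.
\begin{enumerate}
\item[(1)] If $Q_1$ is an irreducible factor of $Q$ of multiplicity one, then $u$ acts as $\pm1$ on $A=(\ker Q_1(Y))^0$.
\item[(2)] If $Q=(T+3)Q_2$ with $Q_2(-3)$ odd, then $u$ does not act as $\varepsilon$ on $(\ker(Y+3))^0$ and as $-\varepsilon$ on $(\ker Q_2(Y))^0$, for either sign $\varepsilon$.
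\item[(3)] If $N>10$, then $u$ does not act as $-1$ on $J$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The totally real field $L=\QQ[T]/(Q_1)$ acts on $A$, has degree $\dim A$, and commutes with $u$. If $u|_A\in L$, then $u|_A=\pm1$. Otherwise $L[u|_A]$ is a commutative semisimple algebra of dimension at least $2\dim A$, so $A$ has CM. By Lemma \ref{lem:galois}, we then have $Q_1=T+4$, and $A$ is an elliptic curve with CM by $\QQ(\sqrt{-p})$. But the only automorphisms of such a curve are $\pm1$.

(2) Otherwise the idempotent $Q_2(Y)/Q_2(-3)$ equals $(1+\varepsilon u)/2$. The denominators are coprime, so it lies in $\End(J)$. Being symmetric and non-trivial, it decomposes $J$ as a principally polarized abelian variety. This is impossible for a Jacobian.

(3) Otherwise $\ol X/\langle u\rangle$ is a curve of genus $0$ over $\FF_4$, and $N\le2\cdot5$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:prime level}]
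Recall that $\Aut(X)$ acts faithfully on $J$.

\emph{The cases $(13,A_4)$ and $(17,S_4)$.} Both cubic polynomials above are irreducible, and the second takes the value $3$ at $-3$. Lemma \ref{lem:signs} shows that $\Aut(X)$ is trivial.

\emph{The case $(11,S_3)$.} By Lemma \ref{lem:signs}(1), the group $\Aut(X)$ embeds in $\{\pm1\}^3$. By parts (2) and (3), only the identity has equal signs on the factors corresponding to $T$ and $T+4$. So $|\Aut(X)|\le2$. As $S_3$ is normal in a subgroup $D_6$, there is a modular involution, and it generates $\Aut(X)$.

\emph{The case $(19,A_5)$.} The group $\Gamma$ is irreducible at every prime, so the only $\Gamma$-stable lattices in $\QQ^2$ are the multiples of $\ZZ^2$. Hence its normalizer in $\PGL_2^+(\QQ)$ lies in $\PSL_2(\ZZ)$. Since $A_5$ is self-normalizing in $\PSL_2(\FF_{19})$, the only modular automorphism is the identity. So the hyperelliptic involution is exceptional. By Lemma \ref{lem:signs}(1), it generates $\Aut(X)$.

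\emph{The case $(11,C_2^2)$.} Let $E$ be the curve $(11,A_4)$. It has a model $X_{S_4}(11)$ over $\QQ$, attached to the inverse image of $S_4\subset\PGL_2(\FF_{11})$. By Ligozat \cite{Lig77}, this is an elliptic curve of conductor $121$ with $E(\QQ)=\{0\}$. The projection $\pi\colon X\to E$ is cyclic of degree $3$, with modular deck transformations. Its branch locus $\Sigma$ consists of the four elliptic points of order $3$, and is Galois-stable. By Lemma \ref{lem:signs}(1) applied to $T+3$, every $u\in\Aut(X)$ satisfies $\pi_*u_*=\pm\pi_*$. So $u$ descends to a map $z\mapsto\pm z+b$ of $E$ preserving $\Sigma$. It suffices to show that the identity is the only such map.

We first describe $\Sigma$ modulo $2$. The group defining $E$ contains the scalars, so $\Phi$ is the usual Frobenius over $\FF_4$, and $E(\FF_4)=\cS$ has $8$ points. They are the orbits of a subgroup $A_4$ on the $55$ cosets. This group has exactly one fixed point, and so does its subgroup $C_2^2$, because the subgroups $C_2^2$ of $\PSL_2(\FF_{11})$ are conjugate and have normalizer $A_4$. Together with $e_2=3$ and $e_3=4$, this shows that the values of $e(P)$ on $\cS$ are
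\[
12,\quad3,\ 3,\ 3,\quad2,\quad1,\ 1,\ 1.
\]
An element of order $3$ has one fixed point in each of the four orbits with $3\mid e(P)$, so $\Sigma$ reduces bijectively onto these four points.

The Frobenius over $\FF_2$ is an involution of $\cS$ preserving $e(P)$, so it fixes a point of each of the four types. Also $|E(\FF_2)|$ divides $8$ and is at most $5$. Therefore $E(\FF_2)$ consists of exactly one point of each type. As $E(\FF_4)$ has order $8$ in characteristic $2$, it is cyclic, and Frobenius acts on it as multiplication by $5$. Consequently the reduction of $\Sigma$ contains exactly two points of order $8$, of the form $a$ and $5a$. Since $-a$ is not among them, $\Sigma\ne-\Sigma$.

Now suppose that a non-trivial translation preserves $\Sigma$. Translations act freely, so one of order $2$ does. Since $E$ has no rational point of order $2$, Galois conjugation shows that all of $E[2]$ preserves $\Sigma$. Then $\Sigma$ is a coset of $E[2]$, and its reduction modulo $2$ has at most two points, a contradiction. It follows that at most one map $z\mapsto b-z$ preserves $\Sigma$. If there were one, then $b$ would be rational, so $b=0$ and $\Sigma=-\Sigma$, which we have excluded.
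\end{proof}

\end{document}
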